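# The Atiyah–Patodi–Singer index formula for general elliptic differential operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the index of boundary value problems for elliptic differential operators of any order on compact manifolds with boundary. Neither selfadjointness nor a product structure is assumed at the boundary, and every Fredholm boundary condition is allowed.

The formula consists of the integral of the Atiyah–Singer form, a universal local boundary integral, the eta invariant of a sequence of complex eigenvalues, and the index of a Fredholm pair. In odd dimensions both integrals vanish. For operators naturally associated with a Riemannian or spin structure, the boundary integrand is a Chern–Simons form. In particular, we obtain the Atiyah–Patodi–Singer theorem for the Rarita–Schwinger operator.

## 1. Introduction

On a closed manifold, the Atiyah–Singer theorem gives the index of every elliptic operator. The theorem of Atiyah, Patodi, and Singer [APS] for manifolds with boundary has a much narrower scope. It concerns first-order operators of the form $\sigma_0(\partial_t+A)$ near the boundary, with $A$ selfadjoint, and expresses the index through a heat coefficient and the eta invariant of $A$. The heat coefficient is a characteristic form for Dirac operators, but not in general. Gilkey [Gi2] and Grubb [Gr1] removed the product assumption at the cost of a local boundary integral, with $A$ still selfadjoint.

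The analytic theory has since outgrown these hypotheses. Extending [BBl] by Bär and Ballmann, Bär and Bandara [BBn] describe the elliptic boundary conditions of an arbitrary first-order elliptic operator and prove that they give Fredholm operators. Their motivating example is the Rarita–Schwinger operator, whose boundary symbol is not even diagonalisable. Bandara, Goffeng, and Saratchandran [BGS] treat higher order. These works leave open the question of an index formula. Steps towards one are the relative index theorem of Bandara [Ba] and the local index theorem of Richtsfeld [Ri] for geometric first-order operators.

Another line of work concerns cylindrical and conical ends. Piazza [Pi], Melrose and Nistor [MN], and Fedosov, Schulze, and Tarkhanov [FST1] obtain general index formulas. Their interior terms are analytic expressions in the complete symbol, and their boundary terms are regularised traces, such as Melrose's eta invariant of an operator family [Me]. See also the trace expansions in [Gr2]. The interior term has been reduced to the Atiyah–Singer integral for surfaces [FST1] and for toric manifolds [FST2]. The recent end-periodic formula of Savin and Zhuikov [SZ] is again two-dimensional. Savin and Sternin [SS] obtain formulas under parity conditions.

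In this paper we prove a formula with the Atiyah–Singer form in the interior and an eta invariant of eigenvalues on the boundary. It holds in every dimension, for every elliptic differential operator. We also determine the local boundary term in odd dimensions and for all geometric operators.

The proof has two main parts. The first replaces the eigenfunction expansion of [APS]. We write the index as the flux of a parametrix through the boundary, following the trace-defect method of [MN]. We regularise this flux in two ways, by complex powers and by separating the two points of the kernel in the normal direction. Lidskii's theorem identifies the second value with the eta invariant, and the two values differ by an explicit local term. Point splitting of this kind is used for Lorentzian Dirac operators by Bär and Strohmaier [BS].

The second part is a local index theorem. For any elliptic differential operator, the heat coefficient differs from the Atiyah–Singer form by the divergence of a *universal local* vector field. Exactness alone would not suffice, since an arbitrary primitive gives a nonlocal boundary term. Related statements are due to Gilkey [Gi1] for invariants of a metric and to Perrot [Pe] in cyclic cohomology. We carry out the classical reduction to Dirac operators [ABP] once, equivariantly, over the space of all elliptic symbols. This makes the reduction local.

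Section 2 contains the results and Section 3 gives examples. In Section 4 we study the model operator on the cylinder, and in Section 5 the Fredholm theory. Sections 6 and 7 contain the two main parts of the proof, which are combined in Section 8. Two auxiliary facts are proved in the appendix.

## 2. Setup and results

### 2.1. Notation

Symbols are formed by $\partial\mapsto i\xi$. The principal symbol of $D$ is $\sigma_D$ and its formal adjoint is $D^\dagger$. The term of degree $j$ in the symbol of $S$, in a given chart, is $S_j$. We identify densities with functions using the Riemannian volume. For a matrix-valued function $b$ of $\xi\in\mathbb R^n$ we put
$$I[b]=(2\pi)^{-n}\int_{|\xi|=1}\operatorname{tr}b(\xi).$$
A pair $(X,Y)$ of closed subspaces is a Fredholm pair if $X\cap Y$ has finite dimension and $X+Y$ has finite codimension. The difference of these numbers is $\operatorname{ind}(X,Y)$.

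### 2.2. The framework and results

We assume throughout:

- **(S1)** $M$ is a compact Riemannian manifold of dimension $n\ge2$ with smooth boundary $\Sigma$;
- **(S2)** $E,F\to M$ are Hermitian bundles of rank $N$ with metric connections;
- **(S3)** $D$ is an elliptic differential operator of order $m\ge1$ from $E$ to $F$.

Let $t$ be the distance to $\Sigma$. Normal geodesics and parallel transport identify a collar of $\Sigma$, together with its bundles, with part of the cylinder $Z=\mathbb R\times\Sigma$. We give $Z$ the product metric and the pulled-back connections, and put $Z_\pm=\{\pm t\ge0\}$.

**Definition 2.1 (Model operator).** A *model operator* for $D$ is a translation invariant differential operator
$$D_0=p(\partial_t)=\sum_{j=0}^mA_j\partial_t^j$$
of order $m$ on $Z$ whose principal symbol agrees with $\sigma_D$ along $\Sigma$. A number $\lambda$ is an *eigenvalue* of the model if $p(-\lambda)$ is not injective. Its multiplicity is the dimension of the space of solutions of $D_0u=0$ for which $e^{\lambda t}u$ is polynomial in $t$.

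We fix any model operator. If $m=1$, then $D_0=\sigma_0(\partial_t+A)$, where $A$ is an adapted boundary operator in the sense of [BBn]. The eigenvalues are then those of $A$, with algebraic multiplicities. We say that the data have *product form* if the metric, the connections, and $D$ agree near $\Sigma$ with their counterparts on $Z$.

**Definition 2.2 (Eta invariant).** Let $h$ be the total multiplicity of the eigenvalues on the imaginary axis. Using principal branches, put
$$\eta(s)=\sum_{\operatorname{Re}\lambda>0}\lambda^{-s}-\sum_{\operatorname{Re}\lambda<0}(-\lambda)^{-s},\qquad \bar\eta(D_0)=\frac{\eta(0)+h}{2}.$$
For $m=1$ we also write $\bar\eta(A)$.

The Cauchy data of $u\in H^m$ are
$$\gamma u=(\partial_t^ju|_\Sigma)_{j<m}\in\mathcal H:=\bigoplus_{j<m}H^{m-j-\frac12}(\Sigma;E).$$
Choose $r<0$ such that no eigenvalue has real part in $[r,0)$, and set
$$\mathcal H_\pm=\{\gamma u:\ D_0u=0\text{ on }Z_\pm,\ e^{rt}u\in H^m(Z_\pm)\}.$$
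These spaces are independent of $r$, and $\mathcal H=\mathcal H_+\oplus\mathcal H_-$ (Section 4). For a closed subspace $B\subset\mathcal H$, consider
$$D_B:\{u\in H^m(M;E):\gamma u\in B\}\to L^2(M;F).$$
We write $D_{\rm APS}$ when $B=\mathcal H_-$.

Let $\mathcal E$ be the open set of elliptic homogeneous polynomials $\mathbb R^n\to\operatorname{End}\mathbb C^N$ of degree $m$. The group $G=O(n)\times U(N)\times U(N)$ acts on it. We give an $i$-th derivative of the metric the weight $i$, one of a connection form the weight $i+1$, and one of a coefficient of order $j$ in $D$ or $D_0$ the weight $i+m-j$.

**Definition 2.3 (Local invariant).** A *local invariant* is a $G$-equivariant, scalar or tensor valued polynomial in the jets of positive weight of the metric, the connections, and $D$. Its coefficients are smooth functions of $\sigma_D(x)\in\mathcal E$. The jets are taken in normal coordinates and radially parallel frames.

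A *boundary invariant* is defined in the same way at points of $\Sigma$. It may also involve $D_0$. It uses $t$ together with normal coordinates on $\Sigma$, and $O(n-1)$ replaces $O(n)$.

Two local invariants of weight $n$ will appear. The first is the heat coefficient $\alpha(D)$, the constant term in the local expansion of
$$\operatorname{tr}e^{-\varepsilon D^\dagger D}(x,x)-\operatorname{tr}e^{-\varepsilon DD^\dagger}(x,x).$$

The second is the *Atiyah–Singer form* $\operatorname{AS}(D)$, the Chern–Weil representative of the fibre integral of $(-1)^n\operatorname{ch}(\sigma_D)\operatorname{Td}(TM\otimes\mathbb C)$, with orientations as in [AS]. To be precise, the tautological symbol on $\mathcal E\times\mathbb R^n$ defines in this way a class in $H^n_G(\mathcal E)$, twisted by the determinant of $O(n)$. We fix any representative in the Cartan model [BGV, Chapter 7] and evaluate it on $\sigma_D$ and the connections. Thus $\operatorname{AS}(D)$ involves only $\sigma_D$, $\nabla\sigma_D$, and the curvatures.

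**Theorem 2.4 (Index formula).** *For each $(n,m,N)$ there is a boundary invariant $\beta$ of weight $n-1$ such that the following hold for all $M$, $D$, and $D_0$.*

*(i) The series $\eta(s)$ converges for $\operatorname{Re}s>n-1$, extends meromorphically to $\operatorname{Re}s>-\frac12$, and is regular at $0$.*

*(ii) $D_B$ is Fredholm if and only if $(B,\mathcal H_+)$ is a Fredholm pair. In that case*
$$\operatorname{ind}D_B=\int_M\operatorname{AS}(D)+\int_\Sigma\beta-\bar\eta(D_0)+\operatorname{ind}(B,\mathcal H_+).$$

**Corollary 2.5.** *In the terminology of [BBn], let $m=1$, let $A$ be an adapted boundary operator, and let $r$ be an admissible spectral cut. Let $B$ be an elliptic boundary condition with associated finite-dimensional spaces $W_\pm$. Then, with $\beta$ evaluated for $D_0=\sigma_0(\partial_t+A-r)$,*
$$\operatorname{ind}D_B=\int_M\operatorname{AS}(D)+\int_\Sigma\beta-\bar\eta(A-r)+\dim W_+-\dim W_-.$$

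Every interior vector field along $\Sigma$ is the unit normal of some metric, so this covers the arbitrary transversals of [BBn].

Theorem 2.4 rests on the next two results. Let $Q_0$ be a parametrix of $D_0$, and put $T=p'(\partial_t)Q_0$ and $\Delta_0=D_0D_0^\dagger$. In coordinates $(t,y)$, with $\tau$ dual to $t$, define
$$\beta_0=I\Big[\tfrac1{2m}(T\log\Delta_0)_{-n}-T_{-n}\log|\tau|\Big]\,|dy|.\tag{2.1}$$

**Theorem 2.6.** *The expression $\beta_0$ is a boundary invariant of weight $n-1$. There is another such invariant $\beta_1$, which vanishes for data of product form, such that*
$$\operatorname{ind}D_{\rm APS}=\int_M\alpha(D)+\int_\Sigma(\beta_0+\beta_1)-\bar\eta(D_0).$$

**Theorem 2.7 (Local index theorem).** *For each $(n,m,N)$ there is a vector valued local invariant $Y$ of weight $n-1$ with*
$$\alpha(D)=\operatorname{AS}(D)+\operatorname{div}Y.$$

The field $Y$ comes from a homotopy supplied by Bott periodicity, and we do not have a closed expression for $\beta$ in general. The following two theorems make the formula fully explicit for large classes.

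**Theorem 2.8 (Odd dimensions).** *If $n$ is odd, then $\operatorname{ind}D_{\rm APS}=-\bar\eta(D_0)$.*

Now let $n$ be even and let $G_0$ be $SO(n)\times U(k)$ or $\operatorname{Spin}(n)\times U(k)$. Suppose that $M$ is oriented or spin, respectively, and carries an auxiliary Hermitian bundle of rank $k$ with metric connection.

**Definition 2.9 (Geometric operator).** We call $D=\sum_{j\le m}d_j\nabla^j$ *geometric* if $E$ and $F$ are associated with unitary $G_0$-modules $V_E$ and $V_F$, and each $d_j$ is a $G_0$-equivariant polynomial of weight $m-j$ in the Riemannian and auxiliary curvatures and their covariant derivatives. Its *canonical model* is the same expression on $Z$.

Let $\Phi$ be the part of degree $n$ of
$$(-1)^{n/2}\,\frac{\operatorname{ch}V_E-\operatorname{ch}V_F}{e}\,\operatorname{Td}(TM\otimes\mathbb C),$$
where $e$ is the Euler class. This is an invariant polynomial on the Lie algebra of $G_0$ [AS, Proposition 2.17]. Let $\operatorname{cs}\Phi$ be the transgression form with $d\operatorname{cs}\Phi=\Phi(\nabla^Z)-\Phi(\nabla^M)$. Its pullback to $\Sigma$ vanishes if $\Sigma$ is totally geodesic.

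**Theorem 2.10 (Geometric operators).** *For a geometric elliptic operator with its canonical model,*
$$\operatorname{ind}D_{\rm APS}=\int_M\Phi(\nabla^M)+\int_\Sigma\operatorname{cs}\Phi-\bar\eta(D_0).$$
*In particular, $\bar\eta(D_0)$ is real.*

## 3. Examples

### 3.1. A boundary term in product form

On $\Sigma=\mathbb R/2\pi\mathbb Z$, let $D_0=\partial_t-i\partial_y+c$ with $0<\operatorname{Re}c<1$. The eigenvalues are $k+c$, $k\in\mathbb Z$, and the Hurwitz zeta function gives $\bar\eta=\frac12-c$.

Write the symbol of $D_0$ as $w+c$, so that $\tau=\operatorname{Im}w$. On $|w|=1$ we have
$$T_{-2}=-cw^{-2},\qquad \tfrac12(T\log\Delta_0)_{-2}=w^{-1}\operatorname{Re}(c/w).$$
Since $\int_0^{2\pi}e^{-2i\theta}\log|\sin\theta|\,d\theta=-\pi$, formula (2.1) gives $\beta_0=(\bar c-c)/4\pi$. Hence
$$\bar\eta-\int_\Sigma\beta_0=\tfrac12-\operatorname{Re}c.$$
The boundary term cancels the imaginary part of $\bar\eta$. As $\alpha(D)$ is real, the formula of [APS] cannot hold unchanged without selfadjointness, even in product form.

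### 3.2. The Rarita–Schwinger operator

Let $M$ be spin and let $n\ge4$ be even. The chiral Rarita–Schwinger operator $D$ maps sections of $S^{3/2,+}$ to sections of $S^{3/2,-}$, where $S^\pm\otimes TM=S^{3/2,\pm}\oplus S^\mp$. It is geometric and elliptic [BBn, §3.3]. The splitting gives $\Phi=\hat A\,(\operatorname{ch}(TM\otimes\mathbb C)+1)$, as in [HS]. Write the operator on the cylinder as $\sigma_0(\partial_t+A)$. Theorem 2.10 yields, for every metric on $M$,
$$\operatorname{ind}D_{\rm APS}=\int_M\hat A(M)\big(\operatorname{ch}(TM\otimes\mathbb C)+1\big)+\int_\Sigma\operatorname{cs}\Phi-\bar\eta(A).$$
For $n=4$ the interior integrand is $\frac{19}{24}p_1$.

The Dirac operator twisted by $TM\oplus\mathbb R$ has the same polynomial $\Phi$. Therefore
$$\bar\eta(A)\equiv\bar\eta(\mathsf D_{\Sigma,T\Sigma})+2\bar\eta(\mathsf D_\Sigma)\pmod{\mathbb Z},$$
where $\mathsf D_\Sigma$ is the boundary Dirac operator and $\mathsf D_{\Sigma,T\Sigma}$ is its twist by $T\Sigma$.

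For odd $n$, Theorem 2.8 applies to the full Rarita–Schwinger operator. On the flat two-tori of [BBn, §3.3], the operator $A$ has Jordan blocks, symmetric spectrum, and $h=4$. If the boundary of a spin three-manifold consists of $b$ such tori, the index is $-2b$.

## 4. Operator theory of the model operator

Since $D_0$ is elliptic, $p(z)$ is elliptic with parameter $z$ in a double sector about the imaginary axis. We use two standard consequences [Sh, §9]. For large $z$ in this sector, $p(z)$ has an inverse, which is an operator with parameter of order $-m$. An operator with parameter of order $-a$ has norm $O(|z|^{b-a})$ from $H^s$ to $H^{s+b}$, for $0\le b\le a$.

By the analytic Fredholm theorem, the eigenvalues are discrete and of finite multiplicity. All but finitely many satisfy $|\lambda|\lesssim|\operatorname{Re}\lambda|$.

We call $D_0$ *invertible* if $h=0$. In that case the Fourier transform in $t$ shows that $D_0:H^m(Z)\to L^2(Z)$ is an isomorphism, and we take $Q_0=D_0^{-1}$. This operator differs from any parametrix by a smooth kernel, so it is a classical pseudodifferential operator. Its kernel decays rapidly, with all derivatives, as $|t-t'|\to\infty$, because $\partial_z^kp(z)^{-1}$ has order $-m-k$.

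**Lemma 4.1.** *The spaces $\mathcal H_\pm$ do not depend on $r$. If $D_0$ is invertible, one may take $r=0$.*

*Proof.* Let $D_0u=0$ on $Z_+$ with $e^{rt}u\in H^m$. Let $\chi(t)$ vanish for $t\le\frac12$ and equal $1$ for $t\ge1$. Then $f=D_0(\chi u)$ is smooth with compact support, and
$$\chi u(t)=\frac1{2\pi i}\int_{\operatorname{Re}z=-r}e^{tz}p(z)^{-1}\tilde f(z)\,dz,\qquad \tilde f(z)=\int e^{-tz}f(t)\,dt.$$
The line can be moved across any closed strip on which $p(z)$ is invertible. The argument for $Z_-$ is the same. ∎

**Lemma 4.2.** *Let $D_0$ be invertible. Then $\mathcal H=\mathcal H_+\oplus\mathcal H_-$, with bounded projections $\Pi_\pm$. For $u\in H^m(Z_+)$,*
$$\|\Pi_-\gamma u\|\lesssim\|D_0u\|,\qquad \|u\|_{H^m}\lesssim\|D_0u\|+\|\Pi_+\gamma u\|.$$

*Proof.* Let $\mathcal N_\pm$ be the kernel of $D_0$ in $H^m(Z_\pm)$. Consider the map $\mathcal N_+\oplus\mathcal N_-\to\mathcal H$ given by $(u_+,u_-)\mapsto\gamma u_+-\gamma u_-$. It is injective, since solutions with equal Cauchy data glue to a solution in $H^m(Z)$.

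For $u\in H^m(Z_+)$, extend $D_0u$ by zero and apply $Q_0$ to obtain $v$. Then $u-v\in\mathcal N_+$ and $v|_{Z_-}\in\mathcal N_-$. As $\gamma$ is onto, our map is onto and hence an isomorphism. Moreover, $\Pi_-\gamma u=\gamma v$ and $\Pi_+\gamma u=\gamma(u-v)$. Both estimates follow. ∎

For invertible $D_0$, write the kernel of $T=p'(\partial_t)Q_0$ as $T(t-t';y,y')$. For $t\ne0$ it defines a smoothing operator $T(t)$ on $\Sigma$. The next lemma needs no completeness of the root vectors.

**Lemma 4.3.** *Let $D_0$ be invertible. Then $\sum|\lambda|^{-s}<\infty$ for $s>n-1$, and for $t>0$,*
$$\operatorname{Tr}T(t)=\sum_{\operatorname{Re}\lambda>0}e^{-t\lambda},\qquad \operatorname{Tr}T(-t)=-\sum_{\operatorname{Re}\lambda<0}e^{t\lambda}.$$

*Proof.* Replacing $p$ by $A_m^{-1}p$ conjugates $T$, so we may assume $A_m=1$. On $\bigoplus_{j<m}H^{m-1-j}(\Sigma)$, with domain $\bigoplus_{j<m}H^{m-j}(\Sigma)$, define
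$$(\mathbf AU)_j=-U_{j+1}\quad(j<m-1),\qquad(\mathbf AU)_{m-1}=\sum_{j<m}A_jU_j.$$
The equation $D_0u=0$ is equivalent to $(\partial_t+\mathbf A)(\partial_t^ju)_j=0$. So $\mathbf A$ has the eigenvalues and multiplicities of Definition 2.1.

Solving $(z+\mathbf A)U=f$ by substitution shows that $z+\mathbf A$ is invertible whenever $p(z)$ is. The $j$-th diagonal entry of the inverse is
$$p(z)^{-1}\sum_{l>j}A_lz^{l-1}.$$
These entries add up to $p(z)^{-1}p'(z)$.

The resolvent gains one derivative, so its singular values are $O(k^{-1/(n-1)})$. Weyl's inequality gives the first claim. Lidskii's theorem, applied to $(z+\mathbf A)^{-n-1}$, gives
$$\operatorname{Tr}(-\partial_z)^n\big(p'(z)p(z)^{-1}\big)=n!\sum_\lambda(z+\lambda)^{-n-1}.\tag{4.1}$$
Here we have exchanged $p'$ and $p^{-1}$ under the trace. This is allowed because every term of the Leibniz expansion has order at most $-n-1$.

For $z=i\tau$, the operator on the left of (4.1) is the Fourier transform of $t^nT(t)$. Its norm from $L^2$ to $H^{n-1/2}$ is $O(|\tau|^{-3/2})$, so it is integrable in trace norm. On the right,
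$$\sum_\lambda\int|i\tau+\lambda|^{-n-1}d\tau\lesssim\sum_\lambda|\operatorname{Re}\lambda|^{-n}<\infty.$$
We may therefore invert the Fourier transform term by term. The function $n!(i\tau+\lambda)^{-n-1}$ is the transform of $t^ne^{-t\lambda}1_{t>0}$ if $\operatorname{Re}\lambda>0$, and of $-t^ne^{-t\lambda}1_{t<0}$ if $\operatorname{Re}\lambda<0$. ∎

Let $S$ be a classical operator of integer order. In a chart, write its kernel near the diagonal exactly as $(2\pi)^{-n}\int e^{i(x-x')\xi}a(x,\xi)\,d\xi$. Decompose
$$a=\sum_{j>-n}S_j+S_{-n}1_{|\xi|\ge1}+a',\qquad \operatorname{fp}S:=(2\pi)^{-n}\int\operatorname{tr}a'\,d\xi.\tag{4.2}$$
The remainder $a'$ is locally integrable and is $O(|\xi|^{-n-1})$ at infinity.

**Lemma 4.4.** *Let $D_0$ be invertible. As $t\downarrow0$, locally uniformly in a chart,*
$$\operatorname{tr}T(\pm t;y,y)=\sum_{k=1}^{n-1}c_k^\pm(y)t^{-k}+\operatorname{fp}T-I\Big[T_{-n}\Big(\log t+\log|\tau|+\gamma_E\mp\tfrac{i\pi}2\operatorname{sgn}\tau\Big)\Big]+O(t^{1/2}),$$
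*where $\gamma_E$ is Euler's constant.*

*Proof.* We evaluate the inverse Fourier transforms of the terms in (4.2) at $(\pm t,0)$. For $-n<j\le-1$, the transform of $T_j$ is smooth away from $0$ and homogeneous of degree $-n-j$. The transform of $a'$ is Hölder continuous of exponent $\frac12$. For the remaining term, use polar coordinates and
$$\int_1^\infty e^{i\rho s}\,\frac{d\rho}\rho=-\log|s|-\gamma_E+\tfrac{i\pi}2\operatorname{sgn}s+O(|s|).\qquad∎$$

## 5. Boundary value problems

In this section $D_0$ is invertible. For data of product form, $D$ extends by $D_0$ to an operator $\hat D:H^m(\hat M)\to L^2(\hat M)$ on $\hat M=Z_-\cup M$.

**Lemma 5.1.** *For data of product form, $\hat D$ is Fredholm. It has a parametrix $Q$ whose kernel equals that of $Q_0$ for $t,t'<-2$. The remainders $R_E=1-Q\hat D$ and $R_F=1-\hat DQ$ have smooth kernels, and*
$$\operatorname{ind}\hat D=\int_{\hat M}\big(\operatorname{tr}R_E(x,x)-\operatorname{tr}R_F(x,x)\big).$$
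*The integrand vanishes for $t<-2$.*

*Proof.* Choose cutoffs with $\phi_0+\phi_1=1$ and $\psi_i=1$ near $\operatorname{spt}\phi_i$, such that $\psi_0$ is supported in $\{t<0\}$ and $\psi_1$ vanishes for $t\le-2$. With a properly supported parametrix $Q_1$ of $\hat D$, put
$$Q=\psi_0Q_0\phi_0+\psi_1Q_1\phi_1.$$
This is bounded from $L^2$ to $H^m$ and differs from $Q_1$ by a smooth kernel. Outside a compact subset of $\hat M\times\hat M$, the kernels of $R_E$ and $R_F$ are those of $\psi_0Q_0[D_0,\phi_0]$ and $-[D_0,\psi_0]Q_0\phi_0$. They decay rapidly with all derivatives, so both remainders are of trace class. Hence $\operatorname{ind}\hat D=\operatorname{Tr}R_E-\operatorname{Tr}R_F$. ∎

Let $\varphi$ denote the collection of the metric, the connections, and $D$. Let $\varphi_0$ be the corresponding collection on $Z$. Choose $\chi\in C_c^\infty([0,1))$ with values in $[0,1]$ and equal to $1$ near $0$, and put $\chi_\delta(t)=\chi(t/\delta)$. For small $\delta$,
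$$\varphi^s=\varphi+s\chi_\delta(\varphi_0-\varphi),\qquad0\le s\le1,\tag{5.1}$$
is a path of elliptic data with model $D_0$, and $\varphi^1$ has product form.

**Proposition 5.2.** *(i) $D_{\rm APS}$ is Fredholm. Its index is constant along smooth paths of data with fixed model, and equals $\operatorname{ind}\hat D$ in product form.*

*(ii) $D_B$ is Fredholm if and only if $(B,\mathcal H_+)$ is a Fredholm pair. Then*
$$\operatorname{ind}D_B=\operatorname{ind}D_{\rm APS}+\operatorname{ind}(B,\mathcal H_+).$$

*Proof.* The top-order coefficients of $D-D_0$ vanish on $\Sigma$. Hence, for all small $\delta$,
$$\|D_0(\chi_\delta u)\|\le C\|Du\|+C\delta\|u\|_{H^m}+C_\delta\|u\|_{H^{m-1}}.$$
Lemma 4.2 and the interior elliptic estimate give
$$\|\Pi_-\gamma u\|\le C\|Du\|+C\delta\|u\|_{H^m}+C_\delta\|u\|_{H^{m-1}},\tag{5.2}$$
$$\|u\|_{H^m}\lesssim\|Du\|+\|\Pi_+\gamma u\|+\|u\|_{H^{m-1}}.\tag{5.3}$$
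By (5.3), the operator $(D,\Pi_+\gamma):H^m\to L^2\oplus\mathcal H_+$ is semi-Fredholm, so its index is constant along paths. Since $\Pi_+\gamma$ is onto, its kernel and cokernel are isomorphic to those of $D_{\rm APS}$.

In product form, the map $H^m(\hat M)\to L^2(Z_-)$, $u\mapsto(\hat Du)|_{Z_-}$, is onto. Restriction to $M$ identifies its kernel with the domain of $D_{\rm APS}$. Therefore $\hat D$ and $D_{\rm APS}$ have isomorphic kernels and cokernels. Lemma 5.1 and the path (5.1) prove (i).

By (i), the range of $D:H^m\to L^2$ has finite codimension $c$. Let $\mathcal N$ be its kernel and let $q:\mathcal H\to\mathcal H/B$ be the quotient map. As $q\gamma$ is onto, $D_B$ is Fredholm exactly when $q\gamma|_{\mathcal N}$ is, and then $\operatorname{ind}D_B=\operatorname{ind}(q\gamma|_{\mathcal N})-c$.

By (5.2), $\Pi_-\gamma|_{\mathcal N}$ is compact. So $q\gamma|_{\mathcal N}$ is a compact perturbation of
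$$(q|_{\mathcal H_+})\circ(\Pi_+\gamma|_{\mathcal N}).$$
The right factor is Fredholm of index $\operatorname{ind}D_{\rm APS}+c$. The left factor has kernel $B\cap\mathcal H_+$ and cokernel $\mathcal H/(B+\mathcal H_+)$. This proves (ii). ∎

## 6. The index in product form

We use the complex powers $\Delta^{-z}$ and the densities $\zeta_\Delta$ recalled in the appendix.

**Proposition 6.1.** *Suppose that $D_0$ is invertible and that the data have product form. Then $\int_\Sigma I[T_{-n}]=0$, Theorem 2.4(i) holds, and*
$$\operatorname{ind}D_{\rm APS}=\int_M\alpha(D)+\int_\Sigma\beta_0-\tfrac12\eta(0).$$

*Proof.* Write $D$ for $\hat D$. Let $f\in C_c^\infty(\hat M)$ equal $1$ on $M\cup\{t\ge-3\}$ and depend only on $t$ on the cylinder. Put $K_z=Q(DD^\dagger)^{-z}$. For large $\operatorname{Re}z$ its kernel is $C^m$, and integration by parts gives
$$\int f\operatorname{tr}(DK_z)(x,x)-\int f\operatorname{tr}(K_zD)(x,x)=-\int\operatorname{tr}([D,f]K_z)(x,x).\tag{6.1}$$
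Both sides continue meromorphically to $z=0$.

We have $DK_z=(1-R_F)(DD^\dagger)^{-z}$. Also $K_zD=(1-R_E)(D^\dagger D)^{-z}$, up to a holomorphic family of smooth kernels which vanishes at $z=0$. By Lemmas 5.1 and A.1, the left side of (6.1) is
$$\operatorname{ind}\hat D-\int f\alpha(D)+O(z).$$

On the right side,
$$[D,f]=\sum_{l\ge1}\frac{f^{(l)}(t)}{l!}\,p^{(l)}(\partial_t).$$
Over $\operatorname{spt}df$ we may replace $K_z$ by a translation invariant choice of $Q_0\Delta_0^{-z}$, at the cost of $O(z)$. Since $\int f'\,dt=1$ and $\int f^{(l)}\,dt=0$ for $l\ge2$, we obtain
$$\operatorname{ind}\hat D=\int f\alpha(D)-\int_\Sigma\operatorname{tr}(T\Delta_0^{-z})(x,x)+O(z).\tag{6.2}$$

This holds for every such $f$. Hence the translation invariant function $\alpha(D_0)$ has integral zero over $\Sigma$, and $\int f\alpha(D)=\int_M\alpha(D)$. By Lemma A.1,
$$\operatorname{tr}(T\Delta_0^{-z})(x,x)=\frac{I[T_{-n}]}{2mz}+\operatorname{fp}T-\frac1{2m}I[(T\log\Delta_0)_{-n}]+O(z).\tag{6.3}$$
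No other term of (6.2) has a pole, so $\int_\Sigma I[T_{-n}]=0$.

Now put $\theta(t)=\operatorname{Tr}T(t)+\operatorname{Tr}T(-t)$. By Lemma 4.3,
$$\Gamma(s)\eta(s)=\int_0^\infty t^{s-1}\theta(t)\,dt\qquad(\operatorname{Re}s>n-1).$$
Lemma 4.4 expands $\theta$ up to $O(t^{1/2})$, and we have just shown that the coefficient of $\log t$ vanishes. Thus $\eta$ continues as claimed, and $\eta(0)$ is the constant term of $\theta$:
$$\tfrac12\eta(0)=\int_\Sigma\big(\operatorname{fp}T-I[T_{-n}\log|\tau|]\big).\tag{6.4}$$
The constant term of (6.3) is the integrand of (6.4) minus $\beta_0$. Inserting this in (6.2) and using Proposition 5.2 completes the proof. ∎

**Lemma 6.2.** *The expression $\beta_0$ is a boundary invariant of weight $n-1$. It vanishes if $n$ is odd.*

*Proof.* For invertible $D_0$, the constant term of (6.3) and the integrand of (6.4) are determined by expansions of invariantly defined densities. So their difference $\beta_0$ is independent of the chart and the frames. For general $D_0$, apply this to $p(\partial_t-r)$ and let $r\to0$.

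The symbol terms in (2.1) lie $n-1$ steps below the leading ones. By the symbol calculus they are polynomials of weight $n-1$ in the jets, with coefficients smooth in $\sigma_D$ and in $\xi\ne0$.

Differential operators satisfy $S_j(x,-\xi)=(-1)^jS_j(x,\xi)$. This rule passes to parametrices and to products. Since $\Delta_0$ has even order, it also holds for the resolvent symbols of $\Delta_0$, and hence for $\log\Delta_0$. For odd $n$, the integrand of (2.1) is therefore odd in $\xi$. ∎

## 7. The local index theorem

In the next lemma, a local invariant may also depend on an auxiliary real function of weight zero.

**Lemma 7.1.** *Let $L$ be a scalar local invariant, and select some of the fields on which it depends. Suppose that, on the torus with trivial bundles, $\int L\,d\mathrm{vol}$ is constant under smooth variations of the selected fields. Then on every manifold their variation $\dot\varphi$ satisfies*
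$$(L\,d\mathrm{vol})^{\displaystyle\cdot}=\operatorname{div}J(\varphi,\dot\varphi)\,d\mathrm{vol},$$
*where $J$ is a vector valued local invariant, linear in the jets of $\dot\varphi$.*

*Proof.* The variation has the form $\sum_k\langle b_k,\nabla^k\dot\varphi\rangle\,d\mathrm{vol}$, with tensor valued local invariants $b_k$. Repeated use of the Leibniz rule rewrites the sum as $\langle b,\dot\varphi\rangle+\operatorname{div}J$, where $b$ and $J$ are local invariants. By hypothesis, $b=0$ on the torus.

Every germ of data occurs on the torus. Indeed, on a small coordinate ball the metric and the principal symbol are close to their values at the centre. They can be interpolated to these constants without losing positivity or ellipticity. Hence $b=0$ always. ∎

If $L$ has weight $n$ and each variation is given the weight of its field, then $J$ has weight $n-1$.

*Proof of Theorem 2.7.* The central element $(-1,1,(-1)^m)\in G$ acts trivially on $\mathcal E$ and multiplies a jet of weight $k$ by $(-1)^k$. Scalar local invariants of odd weight therefore vanish. For odd $n$ this gives $\alpha=\operatorname{AS}=0$, and we take $Y=0$. From now on $n$ is even.

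a) *A universal homotopy.* Put $\tilde G=\operatorname{Spin}(n)\times U(N)\times U(N)$. By Lemma A.2, $\mathcal E$ has a compact equivariant deformation retract $X$. Equivariant Bott periodicity [At] says that $K_{\tilde G}(X\times\mathbb R^n)$ is the free $K_{\tilde G}(X)$-module generated by Clifford multiplication $S^+\to S^-$. Hence there is a graded $\tilde G$-bundle $W$ on $X$ such that the tautological symbol has the same class as the Dirac symbol
$$c_W:(S\otimes W)^+\to(S\otimes W)^-.$$

Equality of the classes means that there are $\tilde G$-bundles $U,U'$ on $X$ and isomorphisms
$$\mathbb C^N\oplus U\cong(S\otimes W)^\pm\oplus U'$$
under which $\sigma\oplus1$ and $c_W\oplus1$ are homotopic through equivariant isomorphisms over $X\times S^{n-1}$.

We pull everything back to $\mathcal E$ and make it smooth by equivariant approximation. We choose invariant metrics and metric connections, and make the bundle isomorphisms unitary by polar decomposition. Extending homogeneously, we obtain a smooth equivariant family $q(\sigma,s,\xi)$ of elliptic symbols of degree $m$, for $\sigma\in\mathcal E$ and $s\in\mathbb R$, with
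$$q|_{s=0}=\sigma(\xi)\oplus|\xi|^m,\qquad q|_{s=1}=|\xi|^{m-1}c_W(\xi)\oplus|\xi|^m.$$
These choices depend only on $(n,m,N)$.

b) *Quantisation.* Work on an open subset of $M$ with a spin structure. The symbol $\sigma_D$ is a section of the associated bundle with fibre $\mathcal E$. Pulling back $W$, $U$, and $U'$ along it gives Hermitian bundles with connections. Let $\mathsf D$ be the chiral Dirac operator twisted by the graded bundle $\sigma_D^*W$. Modulo smoothing operators, define
$$P_0=D\oplus(\nabla^*\nabla)^{m/2},\qquad P_1=\mathsf D(\mathsf D^\dagger\mathsf D)^{(m-1)/2}\oplus(\nabla^*\nabla)^{m/2}.$$

Let $\operatorname{Op}$ denote quantisation by the exponential map and parallel transport. For a real function $s$, put $q_s(x,\xi)=q(\sigma_D(x),s(x),\xi)$ and
$$P_s=\operatorname{Op}(q_s)+(1-s)\big(P_0-\operatorname{Op}(q_0)\big)+s\big(P_1-\operatorname{Op}(q_1)\big).$$
This operator is elliptic with principal symbol $q_s$. For $s\equiv0$ and $s\equiv1$ it equals $P_0$ and $P_1$.

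Each homogeneous term of its symbol is a polynomial in finitely many jets of the data and of $s$, with coefficients smooth in $(\sigma_D,s,\xi)$. By (A.1), $\alpha(P_s)$ is a local invariant for $\tilde G$. On the torus its integral is the index of $P_s$, which is constant when $s$ varies. Apply Lemma 7.1 to the field $s$ and integrate along the constant functions from $0$ to $1$. This shows that $\alpha(P_0)-\alpha(P_1)$ is the divergence of a $\tilde G$-equivariant local invariant.

c) *The endpoints.* Selfadjoint summands contribute nothing to $\alpha$, and $\zeta_{\Delta^m}=\zeta_\Delta$. So $\alpha(P_0)=\alpha(D)$ and $\alpha(P_1)=\alpha(\mathsf D)$. The local index theorem for Dirac operators [BGV, Theorem 4.1] gives
$$\alpha(\mathsf D)=\big[\hat A(M)\operatorname{ch}(\sigma_D^*W)\big]_n.$$
This is the Chern–Weil evaluation of a Cartan form on $\mathcal E$ representing $[\hat A\operatorname{ch}W]_n$.

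The fibre integral of $\operatorname{ch}(c_W)\operatorname{Td}$ is $\hat A\operatorname{ch}W$, by the universal calculation in [AS, §5]. By a), this Cartan form is thus cohomologous to the one defining $\operatorname{AS}$. Their difference is the equivariant differential of a Cartan form of degree $n-1$, whose evaluation is a local invariant. Hence $\alpha(\mathsf D)-\operatorname{AS}(D)$ is also the divergence of a local invariant.

d) *Descent.* We now have $\alpha(D)-\operatorname{AS}(D)=\operatorname{div}Y$ with $Y$ equivariant under $\tilde G$. This group acts on the jets and on $Y$ through $SO(n)\times U(N)\times U(N)$, so the local spin structure plays no role. The left side is $G$-invariant and has weight $n$. We average $Y$ over the two local orientations and keep its part of weight $n-1$. ∎

## 8. The index formulas

*Proof of Theorem 2.6 and Theorem 2.4(i).* First let $D_0$ be invertible. The index is constant along the path (5.1), and Proposition 6.1 applies to $\varphi^1$. Lemma 7.1 applies to $\alpha$, with all fields selected. The divergence theorem gives
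$$\int_M\alpha(\varphi^1)-\int_M\alpha(\varphi)=\int_\Sigma\beta_1,\qquad \beta_1=-\int_0^1\big\langle J\big((1-s)\varphi+s\varphi_0,\ \varphi_0-\varphi\big),\partial_t\big\rangle\,ds.$$
The cutoff does not appear because it equals $1$ near $\Sigma$. Thus $\beta_1$ is a boundary invariant of weight $n-1$, and it vanishes in product form. This proves both assertions for invertible $D_0$.

In general, take $r<0$ close to $0$. The model $D_r=e^{rt}D_0e^{-rt}=p(\partial_t-r)$ has eigenvalues $\lambda-r$ and is invertible. Define the triangular matrix $U_r$ by $\gamma(e^{rt}u)=U_r\gamma u$. The spaces of Cauchy data for $D_r$ are $U_r\mathcal H_\pm$, so $\mathcal H=\mathcal H_+\oplus\mathcal H_-$.

By Rellich's theorem, $U_r-1$ is compact on $\mathcal H$. Hence $(D,\Pi_+U_r^{-1}\gamma)$ is a compact perturbation of $(D,\Pi_+\gamma)$, and $\Pi_-U_r^{-1}|_B$ is a compact perturbation of $\Pi_-|_B:B\to\mathcal H_-$. The two models therefore give the same $\operatorname{ind}D_{\rm APS}$, the same Fredholm pairs, and the same $\operatorname{ind}(B,\mathcal H_+)$. In particular, Proposition 5.2(ii) and the homotopy invariance in 5.2(i) hold for every model.

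The function $\theta$ belonging to $D_r$ is $e^{rt}\Theta_+(t)-e^{-rt}\Theta_-(t)$, where
$$\Theta_+(t)=\sum_{\operatorname{Re}\lambda\ge0}e^{-t\lambda},\qquad\Theta_-(t)=\sum_{\operatorname{Re}\lambda<0}e^{t\lambda}.$$
By Lemmas 4.3 and 4.4 for one value of $r$, each $\Theta_\pm$ is a linear combination of $t^{1-n},\dots,t^{-1},\log t,1$, up to $O(t^{1/2})$. By Proposition 6.1, the logarithms cancel in $\Theta_+-\Theta_-$.

The imaginary eigenvalues contribute $h+O(t)$ to $\Theta_+$. The Mellin transform now proves Theorem 2.4(i) for $D_0$, and shows that the constant term of $\Theta_+-\Theta_-$ is $\eta(0)+h$. Consequently $\bar\eta(D_r)$ is a polynomial in $r$ with limit $\bar\eta(D_0)$ as $r\uparrow0$. The invariants $\beta_0$ and $\beta_1$ are also polynomial in $r$. We let $r\uparrow0$ in the formula for $D_r$. ∎

*Proof of Theorem 2.4(ii).* Put $\beta=\beta_0+\beta_1-\langle Y,\partial_t\rangle$. Combine Theorems 2.6 and 2.7 with Proposition 5.2(ii). ∎

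*Proof of Corollary 2.5.* Write $A_r=A-r$ and let $\chi^\pm(A_r)$ be the spectral projectors of [BBn]. For $v\in\chi^\pm(A_r)H^{1/2}$, the section $\exp(-|t||A_r|)v$ solves $D_0u=0$ on $Z_\pm$. It lies in $H^1(Z_\pm)$ by the quadratic estimate [BBn, Lemma 6.5]. Thus $\chi^\pm(A_r)H^{1/2}\subset\mathcal H_\pm$. Both pairs of spaces are complementary, so equality holds. By [BBn, Theorem 2.9 and §8.2], $(B,\mathcal H_+)$ is a Fredholm pair of index $\dim W_+-\dim W_-$. ∎

*Proof of Theorem 2.8.* For odd $n$ we have $\alpha=0$ identically, and hence $\beta_1=0$. Lemma 6.2 gives $\beta_0=0$. Apply Theorem 2.6. ∎

*Proof of Theorem 2.10.* The symbol of $D$ is a fixed point of $G_0$ in $\mathcal E$, and $\nabla\sigma_D=0$. So $\operatorname{AS}(D)$ is obtained by restricting the Cartan form to this point and this group. The Cartan complex of a point has zero differential, so the resulting polynomial depends only on the cohomology class. By [AS, Proposition 2.17] it is $\Phi$.

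Suppose first that the metric and the auxiliary connection are products near $\Sigma$. Then $\beta$ becomes an $SO(n-1)\times U(k)$-invariant polynomial in the curvatures on $\Sigma$ and their covariant derivatives. It has odd weight $n-1$, so the orientation reversing element $-1\in O(n-1)$ changes its sign. Hence $\beta$ times the oriented volume form is a natural $(n-1)$-form which does not depend on the orientation. It is unchanged under constant rescaling of the metric.

By Gilkey's theorem in the form [ABP, Theorem II], a natural form with these properties, polynomial in the jets, is a polynomial in Pontryagin and Chern forms. These have even degree. Therefore $\beta=0$, and Theorem 2.4 proves the product case.

In general, deform the metric and the auxiliary connection as in (5.1), and take the geometric operator of the deformed data. The canonical model stays fixed, and so does the index. Identify the principal bundles along the deformation by maps which are the identity over $\Sigma$. By Stokes' theorem, $\int_M\Phi$ changes by $\int_\Sigma\operatorname{cs}\Phi$. ∎

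## Appendix A. Auxiliary facts

Let $\Delta$ be a classical pseudodifferential operator of order $d>0$ with positive definite principal symbol. Seeley [Se] computes the symbols of its complex powers locally from the symbol of $\Delta$. We write $\Delta^{-z}$ for any properly supported holomorphic family with these symbols which equals the identity at $z=0$, and put $\log\Delta=-\partial_z\Delta^{-z}|_{z=0}$.

Two choices differ by a holomorphic smoothing family which vanishes at $z=0$. The difference $(DD^\dagger)^{-z}D-D(D^\dagger D)^{-z}$ is also such a family, since $D$ intertwines the resolvent parametrices.

The following expansion is due to Kontsevich and Vishik [KV] and to Paycha and Scott [PS].

**Lemma A.1.** *For a classical operator $S$ of integer order, $\operatorname{tr}(S\Delta^{-z})(x,x)$ continues meromorphically from large $\operatorname{Re}z$. In a chart,*
$$\operatorname{tr}(S\Delta^{-z})(x,x)=\frac{I[S_{-n}]}{d\,z}+\operatorname{fp}S-\frac1dI[(S\log\Delta)_{-n}]+O(z).$$

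*Proof.* A symbol term $b_z$ of degree $j-dz$ contributes $I[b_z]/(dz-j-n)$ from the region $|\xi|\ge1$. For $j>-n$, the value at $z=0$ is minus the integral of $(2\pi)^{-n}\operatorname{tr}S_j$ over the unit ball. These values, the integral of the full symbol over the ball, and the integrable remainder add up to $\operatorname{fp}S$. For $j=-n$ we have $b_z=S_{-n}-z(S\log\Delta)_{-n}+O(z^2)$ on the unit sphere. ∎

For $S=1$ there is no pole. We denote the value at $0$ by $\zeta_\Delta$. For an elliptic classical operator $P$ of positive order, we thus have the local densities
$$\zeta_\Delta=-\tfrac1dI[(\log\Delta)_{-n}],\qquad\alpha(P)=\zeta_{P^\dagger P}-\zeta_{PP^\dagger}.\tag{A.1}$$
For differential operators, $\alpha(P)$ is the heat coefficient of Section 2. On a closed manifold, $\int\alpha(P)=\operatorname{ind}P$ [Se].

**Lemma A.2.** *The space $\mathcal E$ has a compact $G$-equivariant deformation retract.*

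*Proof.* The set $\mathcal E$ is open, invariant, and semialgebraic in a Euclidean representation of $G$. Let $\pi$ be the map given by a finite set of generators of the real invariant polynomials. It is proper and separates orbits. So the image $C$ of the complement of $\mathcal E$ is closed and semialgebraic, and $\pi^{-1}(C)$ is exactly that complement.

A closed semialgebraic set is the zero set of a semialgebraic $C^2$ function [DM]. Let $\kappa$ be such a function for $C$. Then $|\sigma|^2+\kappa(\pi(\sigma))^{-2}$ is a proper invariant semialgebraic $C^2$ function on $\mathcal E$. It has finitely many critical values. Its downward gradient flow retracts $\mathcal E$ onto any sufficiently high sublevel set. ∎
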